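\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\bC}{\mathbb C}
\newcommand{\bN}{\mathbb N_0}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fu}{\mathfrak u}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\D}{\mathrm D}
\newcommand{\ol}{\overline}
\newcommand{\adel}{\overline{\partial}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\sm}[1]{\langle #1\rangle}

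\title[Discrete Series over the Quantum Bounded Symmetric Domains]{$L^2$-Dolbeault Cohomology and the Discrete Series over the Quantum Bounded Symmetric Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the $L^2$-Dolbeault cohomology of the homogeneous holomorphic bundles with sufficiently regular parameter over every irreducible quantum bounded symmetric domain, for all $0<q<1$. The cohomology is concentrated in one degree, where it is a simple unitary Harish-Chandra module with explicit lowest type and formal degree. This $q$-deforms the Narasimhan--Okamoto solution of Langlands' conjecture for Hermitian symmetric spaces, and gives discrete series for every Weyl chamber, in every Hermitian type. For an arbitrary parameter we prove an $L^2$-index theorem, which shows that the cohomology is non-zero whenever the parameter is regular.
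\end{abstract}

\section{Introduction}

In this paper we study square-integrable cohomology over the quantum bounded symmetric domains, the non-compact duals of the irreducible quantum flag manifolds. Classically, this is where the discrete series is found. Langlands conjectured that the $L^2$-cohomology of a homogeneous holomorphic bundle with regular parameter lives in a single degree, and forms there an irreducible square-integrable representation. For Hermitian symmetric spaces, and parameters far from the walls, this was proved by Narasimhan and Okamoto \cite{NO}. Schmid settled the general conjecture \cite{Schmid}, and the subject was later rebuilt around the $L^2$-index theorem \cite{AS,CM}.

On the compact side, the $q$-deformed theory is by now well developed. D\'iaz Garc\'ia, Krutov, \'O Buachalla, Somberg, and Strung showed that each homogeneous bundle over an irreducible quantum flag manifold has a covariant holomorphic structure, which is unique if the bundle is simple \cite{DKOSS}. A Borel--Weil theorem followed in \cite{CDO}, and Tanisaki has recently identified the Dolbeault cohomology with derived induction \cite{Tan}.

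The non-compact side was founded by Sinel'shchikov and Vaksman \cite{SV}. Its invariant integrals and holomorphic discrete series are described in the monograph \cite{Vak}, and a first step towards cohomological induction was taken in \cite{SSV1}. For the other Weyl chambers much less is known. The constructions we are aware of use Gelfand--Tsetlin formulae in the $A$-series, see for example \cite{GIK,ABHST}. To our knowledge, both the existence of the non-holomorphic discrete series in general type, and its realisation in $L^2$-cohomology, have remained open.

Our main result, Theorem \ref{thm:main}, solves both problems for all sufficiently regular parameters, which is to say, in the generality of \cite{NO}. The classical proof relies on Harish-Chandra's character theory and on a formula for the Laplacian. We have no quantum version of the former, and the direct analogue of Parthasarathy's formula is known to fail \cite{Mat}. We use instead the principle behind \cite{DKOSS}. A covariant operator is determined by a map of Levi modules, and a central grouplike element $Z$ of the Levi subalgebra rules out most such maps. In \cite{DKOSS} this forces a curvature to vanish. Here it reduces the trace property of a certain functional on covariant operators to the comparison of two norms. The resulting trace, whose weights are Gaussians, gives an $L^2$-index theorem for every parameter. A second comparison of central characters, now for the whole quantum group, gives the vanishing theorem.

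Some further ideas are borrowed. The contracted algebras of \S\ref{sec:Fock} go back to Kashiwara's boson algebra \cite{Kas}, and were studied with their coproducts by De Commer \cite{DC}. Producing discrete series from an index is the strategy of Atiyah and Schmid \cite{AS}. Lemma \ref{lem:CO} is the argument of Casselman and Osborne \cite{CO}, and Proposition \ref{prop:lowest} adapts one of Hotta and Parthasarathy \cite{HP}.

The material is arranged as follows. In \S2 we recall the Hermitian real forms, the quantised nilradical, and its Fock modules.

In \S3 we introduce sections of homogeneous bundles, describe the covariant operators between them, and construct the trace.

In \S4 we apply these results to the Dolbeault complex, proving first the index theorem and then the main theorem.

\section{Preliminaries}

In this section we fix notation and collect the known results that we need. Inner products are linear in the second variable.

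\subsection{Drinfeld--Jimbo Quantum Groups and Hermitian Real Forms}

Let $\fg$ be a complex simple Lie algebra, with positive roots $\Phi^+$, simple roots $\alpha_i$, weight lattice $\mathcal P$, Weyl group $W$, and half-sum of positive roots $\rho$. Short roots have squared length $2$. For a set of roots $Q$, we write $\sm Q$ for the sum of its elements. Fix $0<q<1$, and put $q_i:=q^{(\alpha_i,\alpha_i)/2}$. The algebra $U:=U_q(\fg)$ has generators $E_i$, $F_i$, and $K_\nu$, for $\nu\in\mathcal P$, with the conventions of \cite{Jan}. In particular, for $K_i:=K_{\alpha_i}$,
\begin{align*}
\Delta(E_i)=E_i\otimes 1+K_i\otimes E_i, & & \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i.
\end{align*}

Choose a simple root $\alpha_s$ with coefficient $1$ in the highest root. The remaining simple roots define a Levi subalgebra $\fl$, with associated data $\Phi_\fl^+$, $W_\fl$, and $\rho_\fl$. We put $\Phi_\fu:=\Phi^+\setminus\Phi^+_\fl$ and $M:=|\Phi_\fu|$. The \emph{Hermitian real form} of $U$ is the Hopf $*$-structure
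\begin{align*}
K_\nu^*=K_\nu, & & E_s^*=-K_sF_s, & & E_j^*=K_jF_j \quad (j\neq s).
\end{align*}
Let $U_\fl$ be the subalgebra generated by all $K_\nu$, and by $E_j,F_j$, for $j\ne s$. Adjoining $E_s$, respectively $F_s$, gives Hopf subalgebras $U_\fp^+$ and $U_\fp^-$. The element $Z:=K_{\varpi_s}$ is central and grouplike in $U_\fl$.

We write $\chi_\Lambda$ for the character by which the centre of $U$ acts on a module of highest weight $\Lambda-\rho$. Let $\mathcal R$ be the universal $R$-matrix. For a finite-dimensional type-$1$ module $T$, the quantum trace of $\mathcal R_{21}\mathcal R$ over $T$, taken in the first leg, is a central element $z_T$, and
\begin{equation}\label{eq:centre}
\chi_\Lambda(z_T)=\sum\nolimits_\nu q^{2(\Lambda,\nu)},
\end{equation}
where $\nu$ runs over the weights of $T$ with multiplicity \cite{Dr}. Hence two weights have the same central character only if they are $W$-conjugate.

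\subsection{Levi Modules}

For an $\fl$-dominant $\sigma\in\mathcal P$, let $X_\sigma$ be the simple $U_\fl$-module of highest weight $\sigma$. A \emph{Levi module} is a direct sum of such modules, and its \emph{types} are the weights $\sigma$ that occur. Finite-dimensional Levi modules are always given invariant inner products.

We use the following standard facts, see \cite{KTS,NT}. The braiding satisfies
\begin{equation}\label{eq:braid}
\hat R(x\otimes y)=q^{(\mathrm{wt}\,x,\,\mathrm{wt}\,y)}\,y\otimes x+\sum\nolimits_i y_i\otimes x_i,
\end{equation}
where each $y_i$ has higher weight than $y$, and each $x_i$ lower weight than $x$. Put $c(\sigma):=(\sigma,\sigma+2\rho_\fl)$. On a summand $X_\sigma\subseteq X_\tau\otimes X_\nu$ we have
\begin{equation}\label{eq:ribbon}
\hat R^*\hat R=q^{c(\sigma)-c(\tau)-c(\nu)}.
\end{equation}
If $P$ is the projection onto this summand, and $e\in X_\tau$ and $r\in X_\nu\otimes X_\nu^*$ are unit vectors with $r$ invariant, then
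\begin{equation}\label{eq:partial}
\|(P\otimes\id)(e\otimes r)\|^2=\frac{\dim_qX_\sigma}{\dim_qX_\tau\,\dim_qX_\nu}.
\end{equation}
Finally, we introduce the positive numbers
\[
\omega_\sigma:=q^{-c(\sigma)}\dim_qX_\sigma .
\]

\subsection{The Quantised Nilradical}

Write $\ad(x)y=x_{(1)}yS(x_{(2)})$. Let $V:=\ad(U_\fl)E_s$, and let $A$ be the algebra generated by $V$. The following facts are known, see \cite{LS,Zw,SSV2,KTS}.

\begin{enumerate}
\item[(N1)] $V$ is a simple Levi module with lowest weight vector $E_s$. It has a basis $\{z_\beta\}_{\beta\in\Phi_\fu}$, with $z_\beta$ of weight $\beta$.
\item[(N2)] Take any total order on $\Phi_\fu$ refining the usual partial order. The increasing monomials in the $z_\beta$ form a basis of $A$, as do the decreasing monomials. For $\beta<\gamma$, the product $z_\beta z_\gamma$ is a non-zero multiple of $z_\gamma z_\beta$, plus a combination of products $z_{\beta'}z_{\gamma'}$, with $\beta'$ and $\gamma'$ strictly between $\beta$ and $\gamma$.
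\item[(N3)] $A$ is a Koszul algebra.
\item[(N4)] Let $\pi:U_\fp^+\to U_\fl$ be the Hopf projection killing $E_s$. Then $A$ is the space of right coinvariants of $\pi$, and $S(A)$ is the space of left coinvariants. Multiplication $A\otimes U_\fl\to U_\fp^+$ is bijective.
\end{enumerate}

We write $\ol V$ and $\ol A$ for the images of $V$ and $A$ under $*$. The space $\ol V$ is $\ad(U_\fl)$-stable and dual to $V$, with highest weight vector $E_s^*$. Note that $Z$ acts on $V$ by $q_s$, and on $\ol V$ by $q_s^{-1}$.

\subsection{Contractions and Fock Modules}\label{sec:Fock}

For $a,b\in\{0,1\}$, let $U^{a,b}$ be the $*$-algebra defined like $U$, except that
\[
[E_s,F_s]=\frac{aK_s-bK_s^{-1}}{q_s-q_s^{-1}},
\]
or equivalently,
\begin{equation}\label{eq:disc}
E_s^*E_s-q_s^2E_sE_s^*=\frac{b-aK_s^2}{q_s^{-1}-q_s}.
\end{equation}
These algebras have the usual triangular decomposition, and they all contain $U_\fp^\pm$, see \cite{DC}. The formulae for $\Delta$ define coassociative $*$-homomorphisms $U^{a,b}\to U^{c,b}\otimes U^{a,c}$. We put $U_+:=U^{0,1}$, $U_0:=U^{0,0}$, and $U_-:=U^{1,0}$, so that we have a $*$-homomorphism
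\begin{equation}\label{eq:cop}
U\to U_+\otimes U_0\otimes U_-.
\end{equation}
The assignment $E_i\mapsto q_i^{-1}F_i$, $F_i\mapsto q_iE_i$, $K_\nu\mapsto K_{-\nu}$ gives involutive $*$-isomorphisms $\vartheta:U^{a,b}\to U^{b,a}$, which reverse the coproduct.

The \emph{Fock module} is $\F_+:=U_+\otimes_{U_\fp^-}\bC$. We identify it with the graded space $A$, on which $U_\fl$ acts by $\ad$, and $A$ by left multiplication. The generator $F_s$ lowers degree by one, and satisfies
\begin{equation}\label{eq:Leibniz}
F_s(xy)=F_s(x)K_s^{-1}(y)+xF_s(y).
\end{equation}
Twisting $\F_+$ by $\vartheta$ gives a $U_-$-module $\F_-\simeq U_-\otimes_{U_\fp^+}\bC$. The next result is a form of the existence of the Fock representation \cite{Vak}. We include a proof in our conventions.

\begin{lem}\label{lem:Fock}
The invariant Hermitian forms on $\F_\pm$ with $\langle1,1\rangle=1$ are positive definite. Moreover, $A$ acts on $\F_+$, and $S(A)$ acts on $\F_-$, by bounded operators.
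\end{lem}

\begin{proof}
Suppose the radical of the form on $\F_+$ is non-zero, and take a weight vector $x\in A$ of minimal height in it. Then every $F_i$ kills $x$. Let $r_i$ and $r_i'$ be the skew derivations of \cite[Chapter 6]{Jan}. By (N4) we have $r_j(A)=0$, for $j\neq s$, and $r_i'(A)\subseteq A$. Hence $F_i(x)$ is a non-zero multiple of $r'_i(x)$, for every $i$. Only scalars are killed by all the $r_i'$ \cite[Lemma 1.2.15]{Lus}, which is a contradiction.

Now consider the Gram matrix of the vectors $E_{i_1}\cdots E_{i_n}1$ of a fixed weight, with $E_s$ rescaled by $(q_s^{-1}-q_s)^{1/2}$. Its entries are Laurent polynomials in $q$. At $q=1$ it is a Gram matrix for the Fischer inner product on the symmetric algebra of the classical nilradical. By non-degeneracy and (N2), its rank is constant on $(0,1]$. Its signature is therefore constant too, and the form is positive definite. The same follows for $\F_-$.

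Let $n_k$ be the squared norm of $E_s$ on the degree $k$ part of $\F_+$. By \eqref{eq:disc} we have $n_k\le (q_s^{-1}-q_s)^{-1}+q_s^2n_{k-1}$, and so $E_s$ is bounded. Let $\mathsf u$ be the unitary corepresentation corresponding to the Levi module $\F_+$. Then
\[
\mathsf u(E_s\otimes1)\mathsf u^*=\sum\nolimits_\beta z_\beta\otimes u_\beta,
\]
where the $u_\beta$ are linearly independent matrix coefficients of $V$. Slicing with functionals dual to the $u_\beta$ shows that each $z_\beta$ is bounded. On $\F_-$ the operator $F_s$ is bounded, hence so is its adjoint, a multiple of $S(E_s)$. Conjugating by $\mathsf u^*$ instead of $\mathsf u$, we see in the same way that $S(V)$ acts boundedly.
\end{proof}

\section{Covariant Operators and the Trace}

In this section we convert questions about covariant operators into questions about Levi modules, in the spirit of \cite[\S3]{DKOSS}. The goal is the trace of Theorem \ref{thm:trace}.

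\subsection{Sections of Homogeneous Bundles}

Any Levi module is a $U_0$-module on which $E_s$ and $F_s$ act by zero.

\begin{defn}
Let $X$ be a finite-dimensional Levi module. The module of \emph{finite sections} of the homogeneous bundle with fibre $X$ is
\[
\Gamma(X):=\F_+\otimes X\otimes\F_-,
\]
with $U$ acting through \eqref{eq:cop}. Its Hilbert space completion is denoted by $L^2(X)$.
\end{defn}

For $X=\bC$ this is the description of finite functions on the quantum domain as finite rank operators on Fock space \cite{Vak}. The vacuum $1\otimes1$ is the delta function at the origin. In what follows only the definition above is used.

The gradings of $\F_\pm$ give an orthogonal decomposition into finite-dimensional Levi modules $\Gamma^{a,b}(X)$, with $\Gamma^{0,0}(X)=X$. We write $\Gamma_{\le n}(X)$ for the sum of those with $a+b\le n$. The module $\Gamma(X)$ is unitary, and
\begin{equation}\label{eq:EF}
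\begin{aligned}
E_s&\text{ acts as } E_s\otimes1\otimes1+K_s\otimes K_s\otimes E_s,\\
F_s&\text{ acts as } F_s\otimes K_s^{-1}\otimes K_s^{-1}+1\otimes1\otimes F_s.
\end{aligned}
\end{equation}

\begin{prop}\label{prop:free}
The following hold.
\begin{enumerate}
\item The natural map $U\otimes_{U_\fl}X\to\Gamma(X)$ is an isomorphism. The elements of $U$ of degree at most $n$ in $E_s$ and $F_s$ carry $X$ onto $\Gamma_{\le n}(X)$.
\item Each $u\in U$ is bounded on the $\tau$-isotypic component of $\Gamma(X)$, with a bound depending only on $u$ and $\tau$.
\end{enumerate}
\end{prop}

\begin{proof}
1. The $n$-th filtered piece of $U\otimes_{U_\fl}X\simeq A\otimes\ol A\otimes X$ has the same dimension as $\Gamma_{\le n}(X)$, and maps into it. By induction its image contains $\Gamma_{\le n-1}(X)$. By \eqref{eq:EF} the image then contains $(E_s\otimes1\otimes1)\Gamma^{a,b}$ and $(1\otimes1\otimes F_s)\Gamma^{a,b}$, for $a+b=n-1$. For any Levi module $Y$, the subspace $E_s\otimes Y$ generates $V\otimes Y$. Hence the first space generates $\Gamma^{a+1,b}$ as a Levi module. By symmetry, the second generates $\Gamma^{a,b+1}$.

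2. The second term of $E_s$ in \eqref{eq:EF} is $1\otimes1\otimes K_s^{-1}E_s$ followed by the total action of $K_s$. So Lemma \ref{lem:Fock} bounds $E_s$ on each weight space, independently of $X$, and taking adjoints bounds $F_s$. Each generator of $U$ maps an isotypic component into finitely many others, and the claim follows.
\end{proof}

By part 2, the Levi-finite vectors of $L^2(X)$ form a unitary $U$-module. We say that a simple $U$-module belongs to the \emph{discrete series} if it embeds into a module of this form.

\subsection{First-Order Operators}

A \emph{covariant operator} is a $U$-module map $\Gamma(X)\to\Gamma(Y)$. By Proposition \ref{prop:free}, this is the same thing as a Levi module map $X\to\Gamma(Y)$. It has \emph{order at most $n$} if it maps $X$ into $\Gamma_{\le n}(Y)$. We begin with the analogue of the uniqueness argument of \cite{DKOSS}.

\begin{lem}\label{lem:Z}
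The covariant operators $\Gamma(X_\sigma)\to\Gamma(X_\tau)$ of order at most $1$ form a space of dimension at most $1$. It is non-zero precisely when $\sigma=\tau$, or $X_\sigma\subseteq V\otimes X_\tau$, or $X_\tau\subseteq V\otimes X_\sigma$. In these cases $X_\sigma$ is mapped into $\Gamma^{0,0}$, $\Gamma^{1,0}$, and $\Gamma^{0,1}$ respectively.
\end{lem}

\begin{proof}
The element $Z$ acts on $X_\tau$, $V\otimes X_\tau$, and $X_\tau\otimes\ol V$ by three different scalars. So at most one of them contains $X_\sigma$. Each is multiplicity-free, since $V$ has one-dimensional weight spaces.
\end{proof}

Let $\D:\Gamma(V\otimes X)\to\Gamma(X)$ be the covariant operator given on the fibre by $v\otimes x\mapsto v\cdot x=v\otimes x\otimes 1$. We need a formula for it away from the origin.

\begin{prop}\label{prop:D}
Let $m_+:\F_+\otimes V\to\F_+$ be the multiplication of $A$. There is a Levi module map $m_-:V\otimes\F_-\to\F_-$, which lowers degree by one and is non-zero in degree one, such that
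\[
\D=m_+\otimes\id\otimes\id-(\id\otimes\id\otimes m_-)\circ(\id\otimes\hat R_{X,V}^{-1}\otimes\id).
\]
\end{prop}

\begin{proof}
Make $\tilde V:=\bC\oplus V\subseteq\F_+$ a $U_0$-module by keeping the action of $U_\fp^-$ and letting $E_s$ act by zero. By \eqref{eq:Leibniz}, multiplication $m_+:\F_+\otimes\tilde V\to\F_+$ is $U_+$-linear.

In the $U_-$-module $\tilde V\otimes\F_-$, the subspace $\tilde V\otimes1$ is killed by $E_s$. As in Proposition \ref{prop:free}, it follows that $\tilde V\otimes\F_-\simeq U_-\otimes_{U_\fp^+}\tilde V$. This is the direct sum of $\F_-$ and the submodule generated by $V\otimes1$. Let $m_-$ be the projection onto $\F_-$. It commutes with $Z$, and so it lowers degree by one on $V\otimes\F_-$. Applying $F_s$ to the identity $m_-(E_s\otimes1)=0$ gives $m_-(E_s\otimes F_s1)=-F_s(E_s)\ne0$.

Next, $\hat R:X\otimes\tilde V\to\tilde V\otimes X$ is $U_0$-linear. Indeed, $F_s$ acts as $1\otimes F_s$ on the source and as $F_s\otimes K_s^{-1}$ on the target. On $V$ it is non-zero only on the lowest weight line, so the claim follows from \eqref{eq:braid}.

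The two terms of the formula therefore define $U$-module maps
\[
\F_+\otimes\tilde V\otimes X\otimes\F_-\to\Gamma(X).
\]
Both are the identity on the submodule $\F_+\otimes\bC\otimes X\otimes\F_-$. Their difference descends to the quotient $\Gamma(V\otimes X)$, and agrees with $\D$ on the fibre.
\end{proof}

Thus $\D$ maps $\Gamma^{a,b}$ into $\Gamma^{a+1,b}\oplus\Gamma^{a,b-1}$. It follows that $\D$ has a formal adjoint $\D^*$, which is covariant by unitarity. We give $V$ the inner product of $\F_+$. For $X_\sigma\subseteq V\otimes X_\tau$, we denote by $\D_{\tau\sigma}:\Gamma(X_\sigma)\to\Gamma(X_\tau)$ the restriction of $\D$.

\begin{lem}\label{lem:norms}
For unit vectors $e\in X_\tau$ and $e'\in X_\sigma$, we have
\begin{align*}
\|\D_{\tau\sigma}e'\|^2=1, & & \|\D^*_{\tau\sigma}e\|^2=\omega_\sigma/\omega_\tau.
\end{align*}
\end{lem}

\begin{proof}
The first identity is immediate. For the second, note that $r:=m_-^*(1)$ is a non-zero invariant vector of $V\otimes\F_-$, lying in degree one. By Proposition \ref{prop:D}, the vector $\D^*_{\tau\sigma}e$ is the $\sigma$-component of $-\big((\hat R^{-1})^*\otimes\id\big)(e\otimes r)$. Hence \eqref{eq:ribbon} and \eqref{eq:partial} give
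\[
\|\D^*_{\tau\sigma}e\|^2=\kappa\,\omega_\sigma/\omega_\tau,
\]
for a constant $\kappa>0$ independent of $\sigma$ and $\tau$.

To find $\kappa$, twist by $\vartheta$ and reverse the order of the tensor factors. This identifies $\Gamma(X)$ unitarily with $\Gamma(X^*)$, and interchanges the two degrees. Let $\sigma'$ and $\tau'$ be the highest weights of $X_\sigma^*$ and $X_\tau^*$, so that $\omega_{\sigma'}=\omega_\sigma$ and $\omega_{\tau'}=\omega_\tau$. By Lemma \ref{lem:Z}, the operator $\D_{\tau\sigma}$ becomes a multiple of $\D^*_{\sigma'\tau'}$. Computing the ratio of the two squared norms on each side gives $\kappa\,\omega_\sigma/\omega_\tau=(\kappa\,\omega_\tau/\omega_\sigma)^{-1}$. Thus $\kappa=1$.
\end{proof}

\begin{cor}\label{cor:generate}
Every covariant operator is a sum of products of order zero operators and of the operators $\D_{\tau\sigma}$ and $\D_{\tau\sigma}^*$. In particular, it has a covariant formal adjoint.
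\end{cor}

\begin{proof}
For order at most one, this follows from Lemmas \ref{lem:Z} and \ref{lem:norms}. By Proposition \ref{prop:free} and semisimplicity, any Levi module map into $\Gamma_{\le n}(Y)$ lifts to $\bigoplus_{k\le n}(V\oplus\ol V)^{\otimes k}\otimes Y$. The covariant operator given on the fibre by $v_1\otimes\cdots\otimes v_k\otimes y\mapsto v_1\cdots v_k\,y$ is a product of $k$ operators of order one.
\end{proof}

\subsection{The Trace}

For a covariant endomorphism $a$ of $\Gamma(X_\sigma)$, the number $\langle e,ae\rangle$ is the same for all unit vectors $e\in X_\sigma$. We define
\[
\Tr(a):=\omega_\sigma\langle e,ae\rangle.
\]
For a general $X$, we decompose it orthogonally into simple modules and sum over the diagonal blocks. The result does not depend on the decomposition.

\begin{thm}\label{thm:trace}
For all covariant operators $a:\Gamma(X)\to\Gamma(Y)$ and $b:\Gamma(Y)\to\Gamma(X)$, we have $\Tr(ab)=\Tr(ba)$.
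\end{thm}

\begin{proof}
The operators $a$ for which this holds for every $b$ are closed under sums, products, and adjoints. They include the operators of order zero. So by Corollary \ref{cor:generate} we may assume that $a=\D_{\tau\sigma}$.

Take unit vectors $e\in X_\tau$ and $e'\in X_\sigma$, and write $ae'=\sum_iv_ie_i$, with $v_i\in V$ and $e_i\in X_\tau$. Since $b$ commutes with $U$,
\begin{align*}
\Tr(ab)=\omega_\tau\langle a^*e,be\rangle, & & \Tr(ba)=\omega_\sigma\sum\nolimits_i\langle v_i^*e',be_i\rangle.
\end{align*}
The vectors $a^*e$ and $v_i^*e'$ lie in $\Gamma_{\le1}(X_\sigma)$, and their $Z$-eigenvalue places them in $\Gamma^{0,1}(X_\sigma)$. Hence both expressions depend only on the component of $b|_{X_\tau}$ in $\Gamma^{0,1}(X_\sigma)$. By Lemma \ref{lem:Z}, this component is a multiple of $a^*|_{X_\tau}$. We may therefore take $b=a^*$, in which case both sides equal $\omega_\sigma$ by Lemma \ref{lem:norms}.
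\end{proof}

\begin{cor}\label{cor:vN}
Every covariant operator is bounded. Let $\mathcal N(X)$ be the von Neumann algebra on $L^2(X)$ generated by the covariant endomorphisms of $\Gamma(X)$. Its elements commute with $U$ on Levi-finite vectors, and $\Tr$ extends to a faithful normal finite trace on it.
\end{cor}

\begin{proof}
It suffices to consider $a:\Gamma(X_\tau)\to\Gamma(X_\nu)$. Choose unit vectors $e_\sigma\in X_\sigma$. The multiplicity space of $\sigma$ in $\Gamma(X_\tau)$ is the space of covariant operators $b:\Gamma(X_\sigma)\to\Gamma(X_\tau)$, with squared norm $\Tr(b^*b)/\omega_\sigma$. Write $a^*e_\nu=ue_\tau$, with $u\in U$, and let $C$ be the bound of Proposition \ref{prop:free} for $u$ and $\tau$. Then
\[
\Tr(b^*a^*ab)=\Tr(abb^*a^*)=\omega_\nu\|u\,b^*e_\tau\|^2\le\omega_\nu C^2\|b^*e_\tau\|^2=\frac{\omega_\nu}{\omega_\tau}\,C^2\,\Tr(b^*b).
\]
This bound is independent of $\sigma$, and so $a$ is bounded.

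Commutation with $U$ passes to weak limits, since $U$ is bounded on isotypic components. The functional $\Tr$ is a finite sum of positive vector functionals, so it is normal, and it remains tracial on the weak closure. It is faithful because $X$ generates $\Gamma(X)$.
\end{proof}

For a projection $P\in\mathcal N(X)$, we call $\Tr(P)$ the \emph{formal degree} of its range.

\section{Holomorphic Bundles and the Discrete Series}

This section contains our main results. We first prove the index theorem. We then establish two auxiliary results, which are responsible for vanishing and for simplicity respectively.

\subsection{The Dolbeault Complex and its Index}

Let $V^{[k]}\subseteq V^{\otimes k}$ be the $k$-th space of the Koszul complex of $A$, that is, the intersection of all shifts of the space of quadratic relations. By (N2) and (N3), its weights are the sums $\sm Q$, for subsets $Q\subseteq\Phi_\fu$ with $|Q|=k$.

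A \emph{parameter} is a weight $\Lambda\in\mathcal P$ such that $(\Lambda,\alpha)>0$ for all $\alpha\in\Phi_\fl^+$. For $0\le j\le M$, put
\[
\Omega^j_\Lambda:=\Gamma\big(V^{[M-j]}\otimes X_{\Lambda-\rho}\big).
\]
This is the module of finite $(0,j)$-forms with values in the bundle whose fibre is $V^{[M]}\otimes X_{\Lambda-\rho}$. Restricting $\D$ along the inclusions $V^{[k]}\subseteq V\otimes V^{[k-1]}$ gives the \emph{Dolbeault operator} $\adel:\Omega_\Lambda^j\to\Omega_\Lambda^{j+1}$. This is the Koszul form of the operator, as used on the compact dual in \cite{KTS}. Up to a scalar, it is on $\Omega_\Lambda^0$ the only covariant operator of order one into $\Omega^1_\Lambda$, by Lemma \ref{lem:Z}.

\begin{lem}\label{lem:CO}
We have $\adel^2=0$. For each central $z\in U$, there is a covariant operator $h$ of degree $-1$ on $\Omega^\bullet_\Lambda$ such that $z-\chi_\Lambda(z)=\adel h+h\adel$.
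\end{lem}

\begin{proof}
By Proposition \ref{prop:free}, the complex is the Koszul complex $A\otimes V^{[\bullet]}$, tensored with $\ol A$ on the left and with $X_{\Lambda-\rho}$ on the right. By (N3) it resolves $U\otimes_{U_\fp^+}X_{\Lambda-\rho}$, on which $z$ acts by $\chi_\Lambda(z)$. Its terms are projective among those $U$-modules which are Levi modules. So the chain map $z-\chi_\Lambda(z)$ is null-homotopic.
\end{proof}

By Corollary \ref{cor:vN}, $\adel$ is bounded. The (reduced) \emph{$L^2$-Dolbeault cohomology} is the space of harmonic forms
\[
\cH^j_\Lambda:=\ker\adel\cap\ker\adel^*\subseteq L^2\big(V^{[M-j]}\otimes X_{\Lambda-\rho}\big).
\]
We denote by $P_j$ the projection onto it, and by $\M^j_\Lambda$ its $U$-module of Levi-finite vectors.

\begin{thm}\label{thm:index}
For every parameter $\Lambda$, the centre of $U$ acts on each $\M^j_\Lambda$ by $\chi_\Lambda$, and
\[
\sum_{j=0}^M(-1)^j\,\Tr(P_j)=d(\Lambda):=q^{2|\rho_\fl|^2-|\rho|^2-|\Lambda|^2}\,
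\frac{\prod_{\alpha\in\Phi^+}\big(q^{-(\Lambda,\alpha)}-q^{(\Lambda,\alpha)}\big)}{\prod_{\alpha\in\Phi_\fl^+}\big(q^{-(\rho_\fl,\alpha)}-q^{(\rho_\fl,\alpha)}\big)}.
\]
In particular, the cohomology is non-zero whenever $\Lambda$ is regular.
\end{thm}

\begin{proof}
The identity of Lemma \ref{lem:CO} involves only bounded operators. Hence for $\xi\in\M^j_\Lambda$, the form $(z-\chi_\Lambda(z))\xi=\adel h\xi$ is both harmonic and exact, and so it is zero.

In each degree, the identity operator is the sum of $P_j$ and the range projections of $\adel$ and $\adel^*$. By polar decomposition, the range projections of $\adel|_{\Omega^j}$ and of its adjoint have the same trace. So the left-hand side equals $\sum_j(-1)^j\Tr(\id_{\Omega^j})$.

Let $\delta$ be the denominator of $d(\Lambda)$. By the Weyl character formula, $\omega_\sigma=f(\sigma+\rho_\fl)$, where
\[
f(\eta):=q^{2|\rho_\fl|^2}\delta^{-1}\sum\nolimits_{v\in W_\fl}\mathrm{sgn}(v)\,q^{-|\eta+v\rho_\fl|^2}.
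\]
Since $f$ is $W_\fl$-antisymmetric, the Brauer--Klimyk rule gives
\[
\Tr(\id_{\Omega^j})=\sum\nolimits_{|Q|=M-j}f\big(\Lambda-\tfrac12\sm{\Phi_\fu}+\sm Q\big).
\]
The Weyl denominator formulae for $\fl$ and $\fg$ give
\[
\prod_{\beta\in\Phi_\fu}\big(e^{\beta/2}-e^{-\beta/2}\big)\sum_{v\in W_\fl}\mathrm{sgn}(v)e^{v\rho_\fl}=\sum_{w\in W}\mathrm{sgn}(w)e^{w\rho}.
\]
Therefore the alternating sum is $q^{2|\rho_\fl|^2}\delta^{-1}\sum_{w}\mathrm{sgn}(w)q^{-|\Lambda+w\rho|^2}$. Expanding the square, and using the denominator formula once more, gives $d(\Lambda)$.
\end{proof}

For the rest of the paper $\Lambda$ is regular. Let $\rho_\Lambda$ be the half-sum of the roots which are positive on $\Lambda$, and put
\begin{align*}
I&:=\{\beta\in\Phi_\fu\,|\,(\Lambda,\beta)>0\}, & J&:=\Phi_\fu\setminus I,\\
\Psi&:=I\cup(-J), & \mu&:=\Lambda-\rho+\sm I=\Lambda+\rho_\Lambda-2\rho_\fl.
\end{align*}
Thus $\Psi$ is the set of non-compact roots which are positive on $\Lambda$, and $\mu$ is the classical Blattner parameter.

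\subsection{An Estimate for the Centre}

The next result takes the place of Parthasarathy's inequality.

\begin{prop}\label{prop:estimate}
There is a constant $c_0\geq0$, depending only on $\fg$, $s$, and $q$, with the following property. Suppose that some $L^2(X)$ contains a non-zero vector of type $\sigma$ on which the centre acts by $\chi_\Lambda$, and that $\sigma$ lies in the Weyl chamber of $\Lambda$. Then
\[
(\Lambda-\sigma,\rho_\Lambda)\le c_0.
\]
\end{prop}

\begin{proof}
In this proof, $C$ denotes constants independent of $X$, $\sigma$, and $\Lambda$. Let $T$ be the simple $U$-module of highest weight $\rho$. Choose a weight basis of $T$, orthonormal for the compact real form. Evaluating the first leg of $\mathcal R$ in $T$ and transposing gives a matrix $t$ over $U_\fp^+$, with $\Delta(t_{ab})=\sum_ct_{ac}\otimes t_{cb}$. Up to sign, the entries obtained from $\mathcal R_{21}$ are the adjoints of those of $t$. So $z_T$ is a linear combination of the elements $t_{ab}^*t_{ab}$.

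The matrix $t^0:=\pi(t)$ comes in the same way from the $R$-matrix of $U_\fl$. Every type of $T\otimes X_\sigma$ has the form $\sigma+\nu$, for a weight $\nu$ of $T$. So by \eqref{eq:ribbon}, the entries of $t^0$ have norm at most $Cm(\sigma)$ on $X_\sigma$, where
\[
m(\sigma):=\max\nolimits_\nu q^{(\sigma,\nu)}.
\]

By (N4), the matrix $y:=t(t^0)^{-1}$ has entries in $A$, and $y':=(t^0)^{-1}t$ has entries in $S(A)$. Let subscripts denote the three tensor factors of $\Gamma(X)$. Then $t$ acts on $\Gamma(X)$ as
\[
t_{[1]}\,t^0_{[2]}\,t_{[3]}=y_{[1]}\,\big(t^0_{[1]}t^0_{[2]}t^0_{[3]}\big)\,y'_{[3]}.
\]
The middle factor is the action of $t^0$ on the Levi module $\Gamma(X)$. The two outer factors are bounded by Lemma \ref{lem:Fock}.

Moreover, the entries of $y'$ lie in a finite-dimensional subspace $Y\subseteq S(A)$ which is stable under the right adjoint action of $U_\fl$. Acting on the last tensor factor, they send a copy of $X_\sigma$ into a quotient of $X_\sigma\otimes Y$. They therefore change the type by a bounded amount. It follows that the entries of $t$ have norm at most $Cm(\sigma)$ on the $\sigma$-isotypic component, and hence that $\chi_\Lambda(z_T)\le Cm(\sigma)^2$.

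Finally, $m(\sigma)=q^{-(\sigma,\rho_\Lambda)}$, while $\chi_\Lambda(z_T)\ge q^{-2(\Lambda,\rho_\Lambda)}$ by \eqref{eq:centre}. Taking logarithms gives the result.
\end{proof}

\subsection{Modules with a Lowest Type}

Let $\Ind$ denote induction to Levi modules from the negative Borel subalgebra of $U_\fl$, that is, the right adjoint of restriction. We recall two facts from \cite{APW}. If $\sigma$ is $\fl$-dominant, then $\Ind\,\bC_\sigma=X_\sigma$, and the higher derived functors vanish on $\bC_\sigma$. Moreover, the derived functors of $\Ind$ commute with tensoring by a Levi module.

\begin{prop}\label{prop:lowest}
Assume that $\mu-\sm Q$ is $\fl$-dominant for all $Q\subseteq\Psi$. Let $\M$ be a $U$-module generated by a copy of $X_\mu$, and having no type $\mu-\beta$ with $\beta\in\Psi$. Then the multiplicity of $\sigma$ in $\M$ is at most the number of ways of writing $\sigma-\mu$ as an $\bN$-linear combination of $\Psi$. In particular, all multiplicities are finite, and $\mu$ has multiplicity one.
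\end{prop}

\begin{proof}
Filter $U$ by the degree in $E_s$ and $F_s$, so that $\gr\,U=U_0$. Let $B\subseteq U_0$ be the algebra generated by $V$ and $\ol V$. Then $\gr\,\M$ is a Levi-equivariant $B$-module quotient of $B\otimes X_\mu$, with the same multiplicities as $\M$.

On $V\otimes\ol V$, the multiplication $m$ of $B$ satisfies $m=m\circ\hat R$. Indeed, both sides are Levi module maps, and by \eqref{eq:disc} and \eqref{eq:braid} they agree on the generator $E_s\otimes E_s^*$. Thus $B\simeq A\otimes\ol A\simeq\ol A\otimes A$. The set $J$ is a lower set of $\Phi_\fu$, and we write $V_J$ for the span of the $z_\gamma$ with $\gamma\in J$. From \eqref{eq:braid} and a dimension count we get
\begin{equation}\label{eq:swap}
V_J\,\ol A=\ol A\,V_J.
\end{equation}

Choose an order as in (N2) in which $J$ precedes $I$. Let $x_1,\dots,x_M$ be the elements $z_\gamma$, for $\gamma\in J$, in increasing order, followed by the elements $z_\beta^*$, for $\beta\in I$, in decreasing order. Their weights are $-\beta_1,\dots,-\beta_M$, where $\Psi=\{\beta_1,\dots,\beta_M\}$. The span of each initial segment is stable under the negative Borel subalgebra. Put $C_i:=B/(Bx_1+\dots+Bx_i)$.

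We claim that right multiplication by $x_i$ gives an exact sequence of Borel-equivariant left $B$-modules
\begin{equation}\label{eq:ses}
0\to C_{i-1}\otimes\bC_{-\beta_i}\to C_{i-1}\to C_i\to0.
\end{equation}
For $i\le|J|$, write $B=\ol A\otimes A$, and use the basis of decreasing monomials of $A$. By (N2), the module $A/(Ax_1+\dots+Ax_{i-1})$ has as a basis the monomials not involving $x_1,\dots,x_{i-1}$. Right multiplication by $x_i$ is well defined on it, and sends this basis injectively into itself. This proves the claim for $i\le|J|$. By \eqref{eq:swap} we have $C_{|J|}=(A/AV_J)\otimes\ol A$, a free right $\ol A$-module. The same argument, applied to $\ol A$, now proves the claim for $i>|J|$. It also shows that $C_M$ has the character of a polynomial ring on generators whose weights are the elements of $\Psi$.

Tensor \eqref{eq:ses} with $\bC_{\mu-\sm Q}$, for $Q\subseteq\{\beta_{i+1},\dots,\beta_M\}$, and apply $\Ind$ in each degree. By induction on $i$, the higher derived functors vanish on $C_i\otimes\bC_{\mu-\sm Q}$, and the induced sequence is exact. In particular, $\Ind(C_i\otimes\bC_{\mu-\sm Q})$ is a quotient of $B\otimes X_{\mu-\sm Q}$. So the kernel of the surjection
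\[
\Ind(C_{i-1}\otimes\bC_\mu)\to\Ind(C_i\otimes\bC_\mu)
\]
is generated over $B$ by a Levi submodule of type $\mu-\beta_i$.

Since $\gr\,\M$ has no such type, the surjection $B\otimes X_\mu\to\gr\,\M$ factors successively through all these modules. Hence $\gr\,\M$ is a quotient of $\Ind(C_M\otimes\bC_\mu)$. A Borel module map out of $X_\sigma$ is determined by the image of the highest weight vector. So by Frobenius reciprocity, the multiplicity of $\sigma$ is at most the dimension of the $(\sigma-\mu)$-weight space of $C_M$. This is finite, and equal to one for $\sigma=\mu$, because $\Lambda$ is positive on $\Psi$.
\end{proof}

\subsection{The Discrete Series}

We can now determine the cohomology. Denote
\[
j(\Lambda):=|J|=\#\{\beta\in\Phi_\fu\,|\,(\Lambda,\beta)<0\}.
\]

\begin{thm}\label{thm:main}
There is a constant $N$, depending only on $\fg$, $s$, and $q$, such that the following hold for every parameter $\Lambda$ with $|(\Lambda,\alpha)|\ge N$ for all roots $\alpha$.
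\begin{enumerate}
\item $\cH^j_\Lambda=0$ for all $j\ne j(\Lambda)$.
\item $\M_\Lambda:=\M_\Lambda^{j(\Lambda)}$ is a simple unitary $U$-module in the discrete series, with central character $\chi_\Lambda$. Its completion has formal degree $|d(\Lambda)|$.
\item The types of $\M_\Lambda$ have finite multiplicity and lie in $\mu+\bN\Psi$. The type $\mu$ occurs exactly once.
\end{enumerate}
\end{thm}

\begin{proof}
Write $\mathrm{ht}(\nu):=(\nu,\rho_\Lambda)$. This is at least $1$ on $\Psi$, and $\mathrm{ht}\sm Q\le2|\rho|^2$ for all $Q\subseteq\Psi$. Put $c_1:=c_0+|\rho|^2$, and consider the finite set
\[
\Sigma:=\{\nu\in\bN\Psi\,|\,\mathrm{ht}(\nu)\le c_1+2|\rho|^2\}.
\]
Choose $N$ so large that $\Lambda-\nu$ and $\mu-\nu$ lie in the open chamber of $\Lambda$, for all $\nu\in\Sigma$.

Let $\nu\in\Sigma$ satisfy $\mathrm{ht}(\nu)\le c_1$. By the Brauer--Klimyk rule, the fibre of the total complex $\Omega^\bullet_{\Lambda-\nu}$ is
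\begin{equation}\label{eq:fibre}
\bigoplus\nolimits_{Q\subseteq\Psi}X_{\mu-\nu-\sm Q}.
\end{equation}
The summand for $Q=\emptyset$ is the only one of type $\mu-\nu$, and it lies in degree $j(\Lambda)$.

1. Suppose that $\cH_\Lambda^j\neq0$, and let $\Sigma'$ be the set of those $\nu\in\Sigma$ for which $\mu-\nu$ is a type of $\M_\Lambda^j$. The projection $P_j$ does not vanish on the fibre of $\Omega^j_\Lambda$, since the fibre generates. So $\Sigma'$ is non-empty by \eqref{eq:fibre}. By Theorem \ref{thm:index} and Proposition \ref{prop:estimate}, every $\nu\in\Sigma'$ satisfies
\[
\mathrm{ht}(\nu)\le c_0+(\mu-\Lambda,\rho_\Lambda)\le c_1.
\]

Take $\nu\in\Sigma'$ of maximal height. For non-empty $Q\subseteq\Psi$, the weight $\nu+\sm Q$ lies in $\Sigma$ but not in $\Sigma'$. Hence, by \eqref{eq:fibre} and Proposition \ref{prop:free}, the complex
\[
\Hom_U\big(\Omega^\bullet_{\Lambda-\nu},\M^j_\Lambda\big)
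\]
has exactly one non-zero term, and so it has non-zero cohomology. The centre acts on this cohomology by $\chi_\Lambda$, through the second argument. By Lemma \ref{lem:CO} it also acts by $\chi_{\Lambda-\nu}$. Thus $\Lambda-\nu$ and $\Lambda$ are $W$-conjugate. They lie in the same open chamber, and so $\nu=0$.

We conclude that $\Sigma'=\{0\}$. So $P_j$ kills every summand of the fibre other than $X_\mu$, which forces $j=j(\Lambda)$.

\medskip

2 and 3. By part 1 and Theorem \ref{thm:index}, we have $\Tr(P_{j(\Lambda)})=|d(\Lambda)|\neq0$. The submodule $\M':=P_{j(\Lambda)}\Omega_\Lambda^{j(\Lambda)}$ of $\M_\Lambda$ is generated by a copy of $X_\mu$. Since $\Sigma'=\{0\}$, it satisfies the hypotheses of Proposition \ref{prop:lowest}. Its isotypic components are therefore finite-dimensional. They are dense in those of $\M_\Lambda$, and so $\M'=\M_\Lambda$. This proves part 3.

Any submodule of $\M_\Lambda$ now has an invariant orthogonal complement. The unique copy of $X_\mu$ lies in one of the two summands, and it generates $\M_\Lambda$. Hence $\M_\Lambda$ is simple.
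\end{proof}

We finish by checking that these modules are distinct, and that for the intermediate chambers they are not of holomorphic type.

\begin{prop}
After enlarging $N$, the modules $\M_\Lambda$ are pairwise non-isomorphic. Thus each sufficiently regular integral central character carries at least $|W|/|W_\fl|$ discrete series modules. If $0<j(\Lambda)<M$, then $\M_\Lambda$ is neither a highest nor a lowest weight module.
\end{prop}

\begin{proof}
Suppose that $\M_\Lambda\simeq\M_{\Lambda'}$ with $\Lambda'\neq\Lambda$. Then $\Lambda'\in W\Lambda$, and so $(\Lambda-\Lambda',\rho_\Lambda)\ge N$. The differences $\mu-\Lambda$ and $\mu'-\Lambda'$ are bounded. So for large $N$ we have $\mu'\notin\mu+\bN\Psi$, contradicting Theorem \ref{thm:main}.

A highest weight vector of type $\sigma$ would give $\sigma+\rho\in W\Lambda$. Since $\sigma\in\mu+\bN\Psi$, we would then have
\[
|\Lambda|^2\ge(\sigma+\rho,\Lambda)\ge|\Lambda|^2+(\sm I,\Lambda),
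\]
which forces $I=\emptyset$. A lowest weight vector of type $\sigma$ would give $\sigma+\rho-\sm{\Phi_\fu}\in W\Lambda$, which forces $J=\emptyset$ in the same way.
\end{proof}

\begin{remark}
For the quantum disc, take $\Lambda=(k-1)\varpi_1$. Then $d(\Lambda)=q^{-k^2/2}(1-q^{2k-2})$. The first factor is the weight $\omega_\mu$ of the fibre, and the second is the familiar normalising constant of the weighted Bergman measure.
\end{remark}

\begin{remark}
Theorem \ref{thm:main} matches the scope of \cite{NO}, but not that of \cite{Schmid}. For a regular parameter close to a wall, we have proved only Theorem \ref{thm:index}, which gives non-vanishing, the central character, and the alternating sum of the formal degrees. For a singular parameter we have proved only that this sum is zero. Removing the constant $N$, and deciding whether the modules $\M_\Lambda$ exhaust the discrete series, are natural next problems.
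\end{remark}

\end{document}
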